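\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{exmp}[equation]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\coker}{coker}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
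\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\pb}{\bar{\pi}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Deformation rings and the mod $p$ Langlands correspondence for $\GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a $p$-adic field and $\rb$ an irreducible two-dimensional mod $p$ representation of its absolute Galois group. Assuming a weak genericity condition, we prove that the representation of $\GL_2(F)$ attached to $\rb$ by the cohomology of Shimura curves has the same universal deformation ring as $\rb$. It follows that its self-extensions form a space of dimension $4[F:\Q_p]+1$, and that its Banach lifts are in bijection with the lifts of $\rb$.
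\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, let $F/\Q_p$ be an extension of finite degree $d$, and put $G=\GL_2(F)$. When $F=\Q_p$, the $p$-adic Langlands correspondence rests on a comparison of deformation problems. For $p\geq5$, an irreducible two-dimensional mod $p$ Galois representation and its supersingular counterpart have the same universal deformation ring (\cite{Col10,Kis10,Pas10}). With other groups in view, Hauseux, Schmidt and Sorensen showed that parabolic induction preserves deformation rings, subject to a genericity condition when $F=\Q_p$ (\cite{HSS}). This leaves the supersingular case. They observe that, outside tori and $\GL_2(\Q_p)$, even the finiteness of the tangent space was unknown there.

For $F\neq\Q_p$ there are far more supersingular representations than Galois representations (\cite{BP12}), and none is finitely presented (\cite{Schr15,Wu21}). Those expected to take part in a correspondence are the Hecke eigenspaces in the mod $p$ cohomology of Shimura curves (\cite{BDJ10}). For unramified $F$ and sufficiently generic Galois representations, the flatness theorem of \cite{BHH23} produces many deformations of these eigenspaces. We know of no earlier upper bound on their deformation rings. In this paper we compute these rings, allowing $F$ to be ramified.

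Let $k$ be a finite field containing the residue field of $F$, and $\Lambda=W(k)$. We write $\Def$ for deformation functors on the category $\Art(\Lambda)$ of Artinian local $\Lambda$-algebras with residue field $k$. Neither the determinant nor the central character is fixed.

\begin{thm}\label{main}
Let $\rb:G_F\to\GL_2(k)$ be absolutely irreducible, and assume that
\begin{equation}\label{gen}
\Hom_{G_F}(\ad\rb\otimes\bar\varepsilon,\ad\rb)=0.
\end{equation}
Every Hecke eigenspace with local Galois representation $\rb$ is a finite direct sum of copies of one admissible smooth $k[G]$-module $\pb=\pi(\rb)$. It satisfies $\End_{k[G]}(\pb)=k$ and has the following properties.
\begin{enumerate}
\item There is an isomorphism of functors $\Def_{\rb}\to\Def_{\pb}$, $\rho\mapsto\pi(\rho)$.
\item The universal deformation rings satisfy $R_{\pb}\simeq R_{\rb}\simeq\Lambda[[x_1,\dots,x_{4d+1}]]$. In particular $\dim_k\Ext^1_G(\pb,\pb)=4d+1$.
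\item Every Banach lift of $\pb$ comes from a unique lift of $\rb$, and every lift of $\rb$ occurs.
\end{enumerate}
\end{thm}

Here $\bar\varepsilon$ is the mod $p$ cyclotomic character. Hecke eigenspaces are defined in Subsection \ref{global}. As in \cite{HSS}, a Banach lift is a unitary Banach representation whose unit ball reduces to $\pb$. The representations $\pi(\rho)$ are explicit on the mirabolic subgroup, and completed cohomology is built from them (Corollary \ref{omega}).

For $F$ unramified and $\rb$ sufficiently generic, the eigenspaces of multiplicity one are irreducible and supersingular (\cite{BHH21}). We do not prove that $\pb$ is irreducible in general, and we do not treat reducible $\rb$.

\begin{exmp}
Condition \eqref{gen} holds for all $\rb$ if $\bar\varepsilon^2$ is ramified, for instance if $F$ is unramified and $p\geq5$. Indeed, the characters of inertia in $\ad\rb\otimes\ad\rb$ are inverted by Frobenius, which fixes $\bar\varepsilon$. For $F=\Q_p$ we recover the dimension $5$ found in \cite{Pas10}.
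\end{exmp}

Theorem \ref{main} supplies the finiteness that is assumed in \cite[Thm.~1.1(4)]{HSS}.

\begin{cor}\label{ind}
Let $F\neq\Q_p$ and let $\rb$ be as above. Let $\bar\chi:(F^\times)^{n-2}\to k^\times$ be a smooth character. The universal deformation ring of the parabolic induction of $\pi(\rb)\boxtimes\bar\chi$ to $\GL_n(F)$ is the Noetherian ring $R_{\rb}\widehat\otimes_\Lambda R_{\bar\chi}$.
\end{cor}

We outline the argument. A Fourier transform turns representations of the mirabolic subgroup into sheaves on the space of divisors of degree $d$ on the Fargues--Fontaine curve. We first show that a Hecke eigenspace becomes a multiple of Laumon's symmetric power of $\rb$. The reason is a symmetry: the Igusa stack shows that a certain cohomology group attached to a divisor $D$ and a point $x$ depends only on $D+x$.

The deformation theorem then needs three further results. Every first-order deformation of Laumon's sheaf comes from $\rb$, by a purity theorem along the diagonals. The central character of $\pb$ cannot be deformed while the mirabolic action stays fixed. Finally, every deformation of $\rb$ gives a representation of $G$, by density of global points.

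Several ideas are borrowed. The passage from symmetric powers to $\GL_2$ is that of Drinfeld and Laumon (\cite{Dri83,Lau87}). For $F=\Q_p$, our mirabolic representation is Colmez's (\cite{Col10}), and the map to the ordinary locus is related to the Kirillov model of \cite{CW21}. Symmetric powers on this space of divisors appear in \cite{BHH22} and in work of Fargues reported in \cite{ALBM}, where the Fourier transform is also studied. For $d=2$, a candidate mirabolic representation is proposed in \cite{BHH26}. That paper asks whether the eigenspaces depend only on $\rb$, and our first step settles this for irreducible $\rb$. The principle that the Borel subgroup controls $G$ is due to Pa\v{s}k\={u}nas (\cite{Pas07}), and the use of a dense set of points follows Kisin (\cite{Kis10}). The purity argument is modelled on \cite{Lut93}.

\subsection{Notation and conventions}

\subsubsection{Groups}
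Let $\varpi_F$ be a uniformizer of $F$ and $q$ the order of its residue field. Let $B\subset G$ be the upper triangular subgroup, $P=\left(\begin{smallmatrix}F^\times&F\\0&1\end{smallmatrix}\right)$, and $N\simeq F$ the unipotent radical. Put $N_m=p^{-m}\cO_F$. Representations of these groups are smooth, on $p$-power torsion $\Lambda$-modules.

We fix an absolutely irreducible $\rb$, put $R=R_{\rb}$, and let $\rho$ be the universal deformation. An $R$-module is \emph{discrete} if each element is killed by an open ideal. Condition \eqref{gen} is used only in Proposition \ref{ext} and Subsection \ref{end}.

\subsubsection{Divisors}
Perfectoid spaces and v-stacks are over $k$. The letter $C$ denotes a complete algebraically closed nonarchimedean field over $k$, and also the point $\Spa(C,\cO_C)$. We use \cite[\S II.1--II.3]{FS21} freely. For a bundle $\mathcal M$ on the Fargues--Fontaine curve of $F$, let $H^0(\mathcal M)$ be its v-sheaf of sections.

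Let $Y^{(n)}$ be the v-sheaf of divisors of degree $n$. Thus $Y=Y^{(1)}$ is the base change to $k$ of $\Spd F/\varphi^\Z$. The sum map $\Sigma:Y^n\to Y^{(n)}$ is a quasi-pro-\'etale cover, whose geometric fibers are the sets of orderings. Let $Y^n_\circ\subset Y^n$ be the locus of distinct points. A \emph{punctured curve over $S$} is the complement in $Y\times S$ of finitely many sections; it is a v-cover of $S$.

The space $\bD=H^0(\cO(1))$ is a perfectoid open disc with coordinate $T$ and the Lubin--Tate group law. The element $\varpi_F$ acts by $T\mapsto T^q$, and $\bD\setminus0\to Y$ is an $F^\times$-torsor. Finite Galois modules define local systems on $Y$. Over $C$, the cover attached to an extension $F'/F$ is the space $Y_C$ for $F'$, and the torsor $\bD\setminus0$ is given by the reciprocity map of the Weil group $W_F$.

Let $\omega$ be the pullback of $\cO(1)$ from the curve of $\Q_p$; it has degree $d$. The trace gives a homomorphism $e:H^0(\omega)\to1+\cO^{\circ\circ}$. Sending $s$ to the character $\chi_s(n)=e(ns)$ identifies $H^0(\omega)$ with $\Spd k[[N]]$. Here
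\[k[[N]]=\varprojlim_m k[N/N_{-m}]\simeq k[[X_1^{1/p^\infty},\dots,X_d^{1/p^\infty}]].\]
The space $Z=H^0(\omega)\setminus0$ is a quasi-compact separated perfectoid space, and an $F^\times$-torsor over $Y^{(d)}$.

\section{Sheaves on spaces of divisors}

\subsection{Coefficients}

Put $\bA=W(\cO^\circ)$, $\fa=W(\cO^{\circ\circ})$ and $\bO=W(\cO)/\fa$. We write $\xi$ for a pseudo-uniformizer and usually omit Teichm\"uller brackets.

For $S$ affinoid perfectoid, an $\bA(S)$-module $M$ is \emph{firm} if each element is killed by a power of $p$ and a power of $\xi$, and $\fa(S)\otimes M\to M$ is bijective. Firm modules are a model for torsion almost modules. In particular, a map between them that is killed by $\fa$ is zero.

For a small v-stack $S$, let $\cQ(S)$ be the category of v-sheaves of $\bA$-modules $\cF$ with the following property. For each totally disconnected $S'\to S$, the module $\cF(S')$ is firm, and $\cF(S'')=\cF(S')\otimes\bA(S'')$ for all affinoid $S''\to S'$. We write $\cQ_A(S)$ for objects with an action of a $\Lambda$-algebra $A$. A sheaf is \emph{constant} if it is pulled back from the base under discussion.

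Recall that $\cO^+/\xi$ is flat over totally disconnected spaces and almost acyclic on affinoids (\cite[Prop.~7.23, 8.8]{Sch17}). D\'evissage, flat descent and \v{C}ech complexes then give the following facts (compare \cite[\S3]{Man22}).
\begin{enumerate}[(Q1)]
\item $\cQ(S)$ is abelian, and closed under extensions and filtered colimits. Membership is v-local, and exactness can be tested at the points $C$. Its objects are acyclic on affinoids lying over a totally disconnected $S'\to S$.
\item The cohomology of its objects turns cofiltered limits of spatial diamonds into colimits.
\item Higher direct images along maps representable in spatial diamonds preserve $\cQ$.
\end{enumerate}
For a firm module $M$ over a perfectoid field, the sections on the disc $|T|\le|c|$ are the finite sums $\sum_{i\geq0}m_i(T/c)^i$, with $i\in\Z[1/p]$. On the circle $|T|=|c|$, negative exponents are allowed too. On an annulus, nonnegative exponents are normalized by the outer radius and negative ones by the inner radius.

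\begin{lem}\label{const}
The functor $V\mapsto V\otimes_\Lambda\bO$ is an equivalence from torsion $\Lambda$-modules to $\cQ(\Spd k)$.
\end{lem}

\begin{proof}
We may restrict to objects killed by $p^n$; put $\bO_n=\bO/p^n$. Let $S=\Spa k((t^{1/p^\infty}))$, and let $t_1,t_2,t_3$ be the coordinates on its powers. A map $\bO_n\to V\otimes\bO$ sends $t^{-a}$ to a finite sum $\sum_{j\le0}v_jt^j$. On the circle $|t_1|=|t_2|$, the relation $t_2^{-a}=(t_1/t_2)^at_1^{-a}$ forces $v_j=0$ for $j\neq-a$. Hence $\Hom(\bO_n,V\otimes\bO)=V$, and the functor is fully faithful. It remains to show that every $\cF$ is generated by maps from $\bO_n$. This suffices, because it also applies to the kernel of $\Hom(\bO_n,\cF)\otimes\bO\to\cF$.

Let $m\in M=\cF(S)$ be killed by $t^c$. View $S\times S$ as a punctured disc over the second factor. On the circle $|t_1|=|t_2|^a$ write
\[p_1^*m=\sum_i m_i(a)(t_1/t_2^a)^i,\qquad m_i(a)\in M,\quad t^{ac}m_i(a)=0.\]
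For $a'<a$, the annulus between the two circles gives $m_i(a)=t^{(a-a')i}m_i(a')$ if $i\geq0$, and $m_i(a')=t^{(a'-a)i}m_i(a)$ if $i<0$. Letting $a'\to0$, we find that $m_i=0$ for $i>0$ and that $\fa m_0=0$. For $i<0$, the rule $t^{ai}\mapsto m_i(a)$ defines a linear map $\mu_i:\bO_n(S)\to M$. Thus
\[p_1^*m=m_0+\sum_{i<0}(p_2^*\mu_i)(t_1^i).\]
On $S\times S\times S$, comparing the coefficients of $t_1^i$ gives $p_2^*\mu_i=p_3^*\mu_i$. So $\mu_i$ descends to a map $\bO_n\to\cF$. Restricting to the diagonal shows that $m-m_0$ lies in the sum of the images. The quotient of $\cF$ by all such images is therefore killed by $\fa$, hence zero.
\end{proof}

\subsection{Liouville theorems}

\begin{lem}\label{liou}
Let $M$ be firm over $C$, and let $h$ be a section of $M$ killed by powers of $p$ and $\xi$. Suppose that we are in one of the following cases.
\begin{enumerate}
\item $h$ is defined on the affine line over an untilt of $C$.
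\item $h$ is defined on $\bD_C\setminus\Xi$, where $\Xi=Ft_1\cup\dots\cup Ft_J$ with $t_j\neq0$, and $h(\varpi_Fz)=\gamma h(z)$ for an automorphism $\gamma$ of $M$.
\end{enumerate}
Then $\fa(h-m)=0$ for some $m\in M$.
\end{lem}

\begin{proof}
After changing $\xi$, we may assume that $\xi M=0$.

(1) Pull back to the perfectoid multiplicative group. On any annulus, the coefficients of the nonconstant monomials are divisible by arbitrarily high powers of $\xi$, since $h$ extends to all larger annuli. So they vanish. Now translate.

(2) Choose $r=|c|<1$ so that the circle $|T|=r$ misses $\Xi$. Rescale each $t_j$ so that $Ft_j$ meets the closed disc $\bD_r$ in $\cO_Ft_j$. Put
\[g=\prod_{j}\ \prod_{a\in\cO_F/\varpi_F^n}\bigl((T-at_j)/c\bigr)^{q^{-n-l}}.\]
We have $|at_j-bt_j|=|t_j|^{q^{v(a-b)}}$. So within distance $|t_j|^{q^n}$ of $\cO_Ft_j$,
\[|g|\le\bigl(|t_j|^{n(1-1/q)}/r\bigr)^{q^{-l}}.\]
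Given $l$, choose $n$ so that these bounds are at most $|\xi|$. Then $gh$ extends by zero to $\bD_r$.

On the circle write $h=h_++h_-$, where $h_-$ collects the negative exponents. Then $gh_-$ has no negative exponents. Let $M_0$ be the module generated by the finitely many coefficients of $h_-$. Modulo the maximal ideal of $\bA(C)$ we have $g\equiv(T/c)^{Jq^{-l}}$. For large $l$, this shows that the coefficients of $h_-$ vanish in the reduction of $M_0$. So $h_-=0$ by Nakayama's lemma.

Now $g(h-h_+)$ is a section on $\bD_r$ which vanishes on the circle, so it is zero. At a point $z\notin\Xi$ we have $|g(z)|\to1$ as $l\to\infty$, uniformly in $n$. Hence $\fa(h-h_+)=0$. Near $0$ the section $h_+$ equals its constant term $m$. The functional equation gives $\fa(\gamma m-m)=0$, and then $\fa(h-m)=0$ everywhere.
\end{proof}

\begin{cor}\label{ff}
Let $S$ be a small v-stack and $M,M'\in\cQ(S)$.
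\begin{enumerate}
\item A map between their pullbacks to an affine line bundle over $S$ is constant.
\item Suppose that $\mathrm{Gal}(F'/F)$ acts on $M$ and $M'$. Then the maps between the associated sheaves on a punctured curve over $S$ are the equivariant maps $M\to M'$. If $S=C$, we may allow on $M'$ any smooth action of $W_F$ which is abelian on $W_{F'}$.
\item For a finite local $R$-algebra $A$, the functor $M\mapsto\rho\otimes_RM$ from $\cQ_A(S)$ to $\cQ_A$ of a punctured curve is fully faithful.
\end{enumerate}
\end{cor}

\begin{proof}
In (2), pass to the cover attached to $F'$. Working v-locally on $S$, choose a section $\sigma$. For a map $f$, Lemma \ref{liou} shows that $f-\sigma^*f$ is killed by $\fa$ on each geometric fiber, so it vanishes. In the last case of (2), apply the lemma on the disc $\bD_C$ for $F'$, with $\gamma$ given by the action of a uniformizer. Part (3) follows from (2), since $A[G_F]$ surjects onto $\End_A(\rho\otimes_RA)$.
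\end{proof}

\begin{lem}\label{small}
Let $\cF\in\cQ$ be a sheaf on an open subset of $Y^n$. Suppose that it becomes constant on a small polydisc around every $C$-point of $(\bD_C\setminus0)^n$ above that subset. Then a subobject of $\cF$ vanishing on $Y^n_\circ$ is zero. Likewise, a subobject of a constant sheaf on an open subset of $Y_C$ is zero if it vanishes outside finitely many points.
\end{lem}

\begin{proof}
Let $m$ lie in the stalk of the subobject at a $C$-point. By (Q2), the constant section $m$ dies in the quotient sheaf on a small polydisc. That polydisc contains $C$-points at which the subobject vanishes, so $m=0$.
\end{proof}

\subsection{Purity}

\begin{prop}\label{purity}
Let $S\subset Y^n$ be open, and let $j:O\to Y\times S$ be the complement of disjoint sections $\sigma_1,\dots,\sigma_r$. Let $\mathcal M$ be a local system of $k$-vector spaces on $Y\times S$. Then $j_*j^*\mathcal M=\mathcal M$ on the \'etale site, and there is an exact sequence
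\[0\to H^1(Y\times S,\mathcal M)\to H^1(O,\mathcal M)\to\bigoplus_iH^0(S,\sigma_i^*\mathcal M(-1)).\]
\end{prop}

\begin{proof}
We work near one section, over a strictly totally disconnected space $S'\to S$. There $Y\times S'$ is the diamond of an open subset of $\Spa W_{\cO_F}(\cO^+(S'))$, and the section is cut out by a generator $\tau$ of the kernel of Fontaine's map. The discs $|\tau|\le|p|^m$ form a basis of neighborhoods, and the punctured discs have connected geometric fibers. This gives the first assertion. It also shows that an extension of a torsor across the section is unique, so that extensions descend.

On a small disc, $\mathcal M$ and $\mu_p$ are constant. So it suffices to attach a canonical, locally constant residue in $\Z/p$ to a $\mu_p$-torsor on a punctured disc, and to show that a torsor with residue zero is trivial near the section.

Suppose first that $S'=C$, and let $m\geq3$. We claim that a $\mu_p$-torsor on the annulus $|p|^{m+7}\le|\tau|\le|p|^m$ becomes isomorphic, on the middle annulus $|p|^{m+4}\le|\tau|\le|p|^{m+3}$, to the torsor of $p$-th roots of $\tau^a$ for a unique $a\in\Z/p$.

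The ring of the annulus is $\mathsf B[1/p]$, where $\mathsf B$ is the $p$-adic completion of
\[W_{\cO_F}(\cO_C)[u,v]/(p^mu-\tau,\ uv-p^7).\]
It is a principal ideal domain (\cite[Cor.~II.1.12]{FS21}), so the torsor is given by a unit $f$. We have $\mathsf B/p^3=(\cO_{C^\sharp}/p^3)[u,v]/(uv)$. Thus the reduction of $\mathsf B$ is a union of two lines, and $\mathsf B$ is the common unit ball of the Gauss norms of the two boundary circles.

On a circle, every unit reduces after scaling to a monomial. Multiplying $f$ by some $[x]\tau^{-a}$, we may assume that it reduces to $1$ on the outer circle. Inverting $f$ if necessary, we may also assume that it has norm at most $1$ on the inner circle. Then $f\in\mathsf B$, and its constant term modulo $p^3$ is a unit. On the middle annulus, $u$, $v$ and $\tau$ are divisible by $p^3$. So there $f\in[y](1+p^3\cO^\circ)$ for some $y\in\cO_C^\times$, and $f$ is a $p$-th power. Uniqueness of $a$ is seen by reduction on a circle. This proves the claim. The same argument shows that $a$ does not depend on $\tau$.

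In general, an isomorphism on a quasi-compact annulus spreads from a point of $S'$ to a neighborhood. So $a$ is locally constant on $S'$. It is independent of $m$, since consecutive middle annuli share a circle. If $a=0$, the torsor is trivial on every middle annulus over $S'$. The circles have connected fibers, so these trivializations can be matched one after another.
\end{proof}

\section{Laumon's sheaf and its deformations}

\subsection{Symmetric powers}

For a discrete $R$-module $M$, put
\[\cT_n(M)=\rho^{\boxtimes n}\otimes_RM\otimes_\Lambda\bO\in\cQ(Y^n),\qquad\cS_n(M)=(\Sigma_*\cT_n(M))^{S_n}\in\cQ(Y^{(n)}),\]
and $\cS=\cS_d$. The stalk of $\cS_n(M)$ at $\sum m_ix_i$ is $\bigotimes_i\Gamma^{m_i}\rho_{x_i}\otimes_RM\otimes\bO(C)$, where $\Gamma^m$ denotes symmetric tensors. Hence $\cS_n$ is exact, and $\Sigma^*\cS_n(M)\subset\cT_n(M)$.

Apply Corollary \ref{ff}(3) in each variable on $Y^n_\circ$, followed by Lemmas \ref{const} and \ref{small}. This shows that $\cT_n|_{Y^n_\circ}$ and $\cS_n$ are fully faithful on modules over any finite local $R$-algebra. In particular $\End(\cS(k))=k$.

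A representation $V$ of $F^\times$ and the torsor $Z\to Y^{(d)}$ define a twist of $V\otimes\bO$, which we denote by $V_Z\in\cQ(Y^{(d)})$.

\begin{lem}\label{abelian}
We have $\Hom(\cS(k),V_Z)=0$. If $V$ is finite, then $\Hom(V_Z,\cS(M))=0$ for every $k$-vector space $M$.
\end{lem}

\begin{proof}
Restrict to the punctured curve of divisors $D'+x$, where $D'$ is a reduced divisor over $C$ and $x\notin D'$. By Corollary \ref{ff}(2), we get a $W_F$-equivariant map between a sum of copies of $\rb$ and a module with abelian action. It is zero. So the original map vanishes on $Y^d_\circ$, and Lemma \ref{small} applies to its image.
\end{proof}

\subsection{A characterization}

Let $\mathrm{add}:Y^{(d)}\times Y\to Y^{(d+1)}$ be the map $(D,x)\mapsto D+x$.

\begin{prop}\label{recog}
Let $A$ be a finite local $R$-algebra, $\cA\in\cQ_A(Y^{(d)})$ and $\cB\in\cQ_A(Y^{(d+1)})$. Let $a:\mathrm{add}^*\cB\to\cA\boxtimes_R\rho$ be an $A$-linear injection with the following properties.
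\begin{enumerate}[(a)]
\item It is an isomorphism where $x\notin D$.
\item There is a character $\zeta:G_F\to A^\times$ such that, for all $C$ and $D'\in Y^{(d-1)}(C)$, the pullback of $\zeta^{-1}\otimes_A\coker a$ to $Y_C$ along $x\mapsto(D'+x,x)$ embeds in a constant sheaf.
\end{enumerate}
Then $\cA\simeq\cS(W)$ for an $A$-module $W$.
\end{prop}

\begin{proof}
We write $\rho$ for $\rho\otimes_RA$, and keep the names $\cA$ and $\cB$ for their pullbacks to $Y^d$ and $Y^{d+1}$.

\step{1} The locus of distinct points.

Starting from $\cA_d=\cA$, we construct $\cA_{j-1}$ on $Y^{j-1}_\circ$ with $\cA_j\simeq\cA_{j-1}\boxtimes\rho$ on $Y^j_\circ$. Regard $O=Y^j_\circ$ as a punctured curve over $S=Y^{j-1}_\circ$, with variable $x_j$. Let $S'\to S$ classify further points $x_{j+1},\dots,x_{d+1}$, distinct from each other and from those of $S$, together with a basis of $\rho$ at each. Let $O'$ be the punctured curve over $S'$ on which $x_j$ avoids all the other points.

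By (a) and induction, $\cA_j$ is a direct summand of $\cB$ on $O'$. As $\cB$ is symmetric, (a) also shows that $\cB|_{O'}=\rho_{x_j}\otimes M$ with $M\in\cQ_A(S')$. By Corollary \ref{ff}(3), $\cA_j|_{O'}$ has the same form. Now $O'\to O$ is a v-cover, and $O'\times_OO'$ is a punctured curve over $S'\times_SS'$. So the same corollary descends this description to $S$.

By Lemma \ref{const}, $\cA_0=W\otimes\bO$ for an $A$-module $W$. We obtain isomorphisms $\alpha:\cA\to\cT_d(W)$ on $Y^d_\circ$ and $\beta=(\alpha\otimes1)a:\cB\to\cT_{d+1}(W)$ on $Y^{d+1}_\circ$. By full faithfulness, there is a unique action of $S_{d+1}$ on $W$ for which $\beta$ is equivariant. We may assume that $W\neq0$ in Step 3.

\step{2} The maps $\alpha$ and $\beta$ extend to injections on $Y^d$ and $Y^{d+1}$.

Extensions are unique by Lemma \ref{small}. For a divisor $D$, let $\nu(D)$ be its degree minus the number of its points. Suppose that $\alpha$ is defined and injective on the open set $\{\nu\le m-1\}$. Then $(\alpha\otimes1)a$ extends $\beta$ injectively to the set where $\nu(x_1+\dots+x_d)\le m-1$. The translates of this set under $S_{d+1}$ cover $\{\nu\le m\}\subset Y^{d+1}$. By uniqueness, the translated maps glue.

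On the punctured curve $\{(D,x):\nu(D)\le m,\ x\notin D\}$, Corollary \ref{ff}(3) writes $\beta a^{-1}$ as $\alpha\otimes1$. This extends $\alpha$ injectively to $\{\nu\le m\}$. By uniqueness again, both maps are equivariant.

\step{3} The group $S_{d+1}$ acts trivially on $W$.

We may replace $A$ by its image in $\End(W)$. Let $I\subset\rho\otimes\rho$ be the submodule generated by the elements $gv-\zeta(g)v$. Let $D'$ be a divisor of degree $d-1$ over $C$. Suppose that, on $Y_C\setminus D'$, the sheaf $\cA$ at $D'+x$ is $\rho_x\otimes W'$ with $W'$ constant. Then (b) and Corollary \ref{ff}(2) give
\begin{equation}\label{contains}
IW'\subset\cB\quad\text{at }D'+2x,\ x\notin D'.
\end{equation}
Take $D'$ reduced, so that $W'$ is a sum of copies of $W\otimes\bO(C)$. The transposition $\tau$ of the two coordinates equal to $x$ acts trivially on $\cB$, which comes from $Y^{(d+1)}$. Thus
\[v\otimes w=\mathrm{flip}(v)\otimes\tau w\qquad(v\in I,\ w\in W).\]
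By Schur's lemma, the image of $I$ modulo $\m_A$ has codimension at most one. So, for a basis $e_1,e_2$ of $\rho$, some $v\in I$ has a unit coefficient on $e_1\otimes e_1$ or on $e_2\otimes e_2$. Comparing that coefficient gives $\tau w=w$. Hence all transpositions act trivially. The displayed identity now gives $I\subset\Gamma^2\rho$, and Nakayama's lemma gives $I=\Gamma^2\rho$.

\step{4} Conclusion.

We now have $\cA\subset\cS_d(W)$ and $\cB\subset\cS_{d+1}(W)$. We prove equality on stalks by induction on $\nu$. By (a), equality for $\cB$ on $\{\nu\le m\}$ implies equality for $\cA$ on $\{\nu\le m\}$.

Assume equality for $\cA$ on $\{\nu\le m-1\}$, and let $\nu(D'+2x_0)=m$. Let $x$ vary in $Y_C$, avoiding the points of $D'$ other than $x_0$. Then $\nu(D'+x)\le m-1$, so $\cS_{d+1}(W)$ at $D'+2x$ is a subsheaf of $\cA\boxtimes\rho$. Its image in $\coker a$ vanishes for $x\notin D'$, by \eqref{contains} and $I=\Gamma^2\rho$. By (b) and Lemma \ref{small}, it vanishes at $x_0$ too.
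\end{proof}

\subsection{First-order deformations}

A class in $H^1(G_F,\ad\rb)$ makes $k[\epsilon]$ an $R$-algebra. It therefore gives a self-extension $\cS(k[\epsilon])$ of $\cS(k)$.

\begin{prop}\label{ext}
Assume \eqref{gen}. This construction is a bijection from $H^1(G_F,\ad\rb)$ to the group of self-extensions of $\cS(k)$ in $\cQ_k(Y^{(d)})$.
\end{prop}

\begin{proof}
Let $\tilde\rho$ be a first-order deformation. On the curve of divisors $D'+x$, with $D'$ reduced, the extension is a multiple of $\tilde\rho$. If it splits, then so does $\tilde\rho$, by Corollary \ref{ff}(2). This proves injectivity. For surjectivity, let $\cE$ be a self-extension. Write $\cS(k)=\cV\otimes\bO$, where $\cV=(\Sigma_*\cT)^{S_d}$ and $\cT=\rb^{\boxtimes d}$ are \'etale sheaves.

\step{1} $\cE=\cU\otimes\bO$ for an \'etale self-extension $\cU$ of $\cV$.

Put $Q=|k|$. The absolute $Q$-Frobenius $\phi$ acts trivially on $Y^{(d)}$, so it acts semilinearly on every object of $\cQ(Y^{(d)})$. Let $\cU$ be the sheaf of $\phi$-equivariant linear maps $\bO/p\to\cE$. Such a map is determined by the image $z$ of $\xi^{-1}$, which satisfies $z=\xi^{Q-1}\phi(z)$.

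Conversely, suppose that $z$ satisfies this equation. If $\xi^c$ kills $z$, then so does $\xi^{(c+Q-1)/Q}$. Hence $\xi^cz=0$ for all $c>1$, and $\xi^{-Q^n}\mapsto\phi^n(z)$ defines a map. So locally $\cU=\ker(1-\xi^{Q-1}\phi)$. On $\cV\otimes\bO$ this operator is surjective with kernel $\cV$, by Artin--Schreier theory. The snake lemma shows that $\cU$ is a self-extension of $\cV$. The five lemma gives $\cU\otimes\bO\simeq\cE$.

\step{2} The class of $\cU$ on $Y^d_\circ$.

This class lies in $H^1(Y^d_\circ,\mathcal M)$, where $\mathcal M=(\ad\rb)^{\boxtimes d}$. Let $O_j\subset Y^d$ be the locus where $x_1,\dots,x_j$ are distinct. Then $O_{j-1}=Y\times S$ with variable $x_j$, and $O_j$ is the complement of the disjoint sections $x_j=x_i$ for $i<j$.

Consider the residue of Proposition \ref{purity} along $x_j=x_i$. Fix all coordinates except $x_i$. The residue becomes a section of a sum of copies of $(\ad\rb\otimes\ad\rb)(-1)$ on a punctured curve over $C$. Such a section is Galois invariant by Corollary \ref{ff}(2), so it vanishes by \eqref{gen}. Hence $H^1(Y^d_\circ,\mathcal M)=H^1(Y^d,\mathcal M)$.

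By Drinfeld's lemma (\cite[Thm.~16.3.1]{SW20}), the fundamental group of $Y^d$ is $G_F^d\times\mathrm{Gal}(\bar k/k)$. Since $H^0(G_F,\ad\rb)=k$, we get
\[H^1(Y^d,\mathcal M)=H^1(G_F,\ad\rb)^{\oplus d}\oplus\Hom(\mathrm{Gal}(\bar k/k),k).\]
Our class is $S_d$-invariant. It is therefore the class of $\tilde\rho^{\boxtimes d}\otimes\lambda$, for a first-order deformation $\tilde\rho$ and a character $\lambda:\mathrm{Gal}(\bar k/k)\to1+\epsilon k$.

\step{3} Extension across the diagonals.

Subtract from $\cU$ the class of $(\Sigma_*\tilde\rho^{\boxtimes d})^{S_d}\otimes\lambda$. We get an extension $\cU'$ which splits on $Y^d_\circ$. The retractions there form a torsor under $\End(\cT)=k$. The group $S_d$ acts on it through a homomorphism $S_d\to k$, which is trivial because $p$ is odd. So there is an equivariant retraction.

By Proposition \ref{purity}, it extends uniquely to an equivariant map $\Sigma^*\cU'\to\cT$ on $Y^d$. Its adjoint $\cU'\to\cV$ is a retraction, so $\cU'$ splits. Finally, $\lambda\otimes\bO$ is a trivial extension by Lemma \ref{const}. Thus $\cE$ comes from $\tilde\rho$.
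\end{proof}

\section{Representations of the mirabolic subgroup}

\subsection{The Fourier transform}

For a representation $M$ of $N$, put
\[H^j_c(N,M)=\varinjlim_mH^j(N_m,M),\]
the limit being taken along corestrictions. Let $\cR=W(k[[N]])$. By Poincar\'e duality for the groups $N_m$, we have $H^j_c(N,M)=\mathrm{Tor}^{\cR}_{d-j}(\Lambda,M)\otimes\delta$, where $\delta$ is the orientation character of $F^\times$. If $N$ acts trivially, this is $M\otimes\delta$ for $j=d$ and zero otherwise.

For $s\in H^0(\omega)$, let $M(s)$ denote the twist by $[\chi_s]^{-1}$. For a representation $V$ of $P$, the groups
\[\cW^j(V)=H^j_c(N,V\otimes_\Lambda\bO(s))\]
form $F^\times$-equivariant objects of $\cQ(Z)$, that is, objects of $\cQ(Y^{(d)})$. Since $V\otimes^L_{\cR}W(\cO)=0$ on $Z$, they are the cohomology sheaves of
\[\Phi(V)=(V\otimes\delta)\otimes^L_{\cR}\fa\,[1-d].\]
In the other direction, for $\cF\in\cQ(Y^{(d)})$ put
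\[\Psi(\cF)=R\Gamma(Z,\cF)\otimes\delta^{-1}[d-1].\]
Its cohomology groups are representations of $P$, with $N$ acting through $\cR$.

\begin{prop}\label{fourier}
\begin{enumerate}
\item There is a natural triangle $\Psi\Phi(V)\to V\to V\otimes^L_{\cR}\Lambda$.
\item The multiplication map $\Phi\Psi(\cF)\to\cF$ is an isomorphism.
\item $\Psi(\cF)$ is concentrated in degrees $\le0$.
\end{enumerate}
\end{prop}

\begin{proof}
The ring $k[[N]]$ has finite Tor-dimension on torsion modules, being a completed colimit of regular rings of dimension $d$. So tensor products commute with the \v{C}ech complexes below.

(1) Cover $Z$ by the $d$ affinoids $\{|X_j|\le|X_i|\text{ for all }j\}$. The \v{C}ech complex of $\fa$ is spanned topologically by monomials of positive total degree. As for projective space, a monomial contributes to cohomology only if its exponents are all nonnegative or all negative. The second case cannot occur. So $R\Gamma(Z,\fa)=\ker(\cR\to\Lambda)$, and we tensor with $V$.

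(2) By d\'evissage we may assume that $p\cF=0$. We check the claim at a point $C\to Z$. Let $S_\bullet$ be the \v{C}ech nerve of a totally disconnected cover $S_0\to Z$, so that $\cF(S_n)=\cF(S_0)\otimes\cO^\circ(S_n)$. Perfect rings are Tor-independent (\cite[Lem.~3.16]{BS17}). Hence $\cO^\circ(S_n)\otimes^L_{k[[N]]}\cO_C$ is discrete, and its completion is almost $\cO^\circ(S_n\times_ZC)$. Therefore
\[R\Gamma(Z,\cF)\otimes^L_{k[[N]]}\m_C=\cF(S_\bullet\times_ZC)=\cF(C).\]

(3) The localization of $Z$ at a point is totally disconnected. By (Q1) and (Q2), the cohomology of $\cF$ can therefore be computed on the spectral space $|Z|$. Its points are valuations of rank at most $d$, by Abhyankar's inequality. So $|Z|$ has Krull dimension at most $d-1$, and \cite[Tag 0A3G]{Stacks} applies.
\end{proof}

\begin{cor}\label{equiv}
\begin{enumerate}
\item The functors $\cW^0$ and $\Psi$ are inverse exact equivalences between two categories that are closed under extensions. The first consists of the $V$ with $H^\bullet_c(N,V)=0$ and $\cW^j(V)=0$ for $j>0$. The second consists of the $\cF$ with $H^i(Z,\cF)=0$ for $i<d-1$.
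\item Suppose that $V_N=0$ and $\cW^j(V)=0$ for $j>0$. Then a map $f:V\to V'$ with $\cW^0(f)=0$ is zero.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) restates the proposition. In (2) we have $\Phi(f)=0$, because $\Phi(V')$ lies in degrees $\geq0$. Also $H^0(\Psi\Phi(V))\to V$ is surjective.
\end{proof}

\subsection{Restriction from $G$}

For a representation $V'$ of $P$, put $i(V')=\mathcal C_c^\infty(N)\otimes V'$ with the diagonal action. It is acyclic for every $N_m$. Summation over $N/N_m$ identifies $H^0_c(N,i(V'))$ with $V'$. Applying this to $V'\otimes\bO(s)$ gives $\cW^0(i(V'))=V'_Z$.

We call $V$ \emph{$P$-cuspidal} if $\Hom_P(V,i(V'))=0$ for all $V'$. This property is stable under extensions and colimits.

\begin{lem}\label{borel}
Let $V'$ be a representation of $G$.
\begin{enumerate}
\item If $V$ is a $P$-cuspidal representation of $G$, every $B$-linear map $f:V\to V'$ is $G$-linear.
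\item Every $P$-cuspidal $B$-subrepresentation $V\subset V'$ is $G$-stable.
\end{enumerate}
\end{lem}

\begin{proof}
In any representation induced from $B$, the functions vanishing on $B$ form a $P$-representation of the form $i(V'')$. For (1), send $v$ to the function $g\mapsto f(gv)-gf(v)$ in $\Ind_B^GV'$. For (2), send $v$ to the function $g\mapsto gv$ in $\Ind_B^G(V'/V)$. Both maps are $B$-linear, with values vanishing on $B$. So both are zero.
\end{proof}

The next result shows that the central character has no freedom of its own.

\begin{prop}\label{centre}
Let $\pi$ be a $P$-cuspidal smooth $k[G]$-module with $\End_P(\pi)=k$. Then $\Ext^1_{k[G]}(\pi,\pi)\to\Ext^1_{k[P]}(\pi,\pi)$ is injective.
\end{prop}

\begin{proof}
Consider a self-extension split over $P$. Write the action of $g$ on $\pi\oplus\epsilon\pi$ as $(1+\epsilon c(g))g$, with $c|_P=0$. As $\End_P(\pi)=k$, the restriction of $c$ to $B$ is a scalar homomorphism $\mu:B/P=F^\times\to k$. By Lemma \ref{borel}, it suffices to show that $\mu=0$.

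For each $v\in\pi$, the function $g\mapsto c(g)v$ is locally constant. The cocycle relation gives
\[c(gb)=c(g)+\mu(b)\quad(b\in B),\qquad c(bg)=b\,c(g)\,b^{-1}\quad(b\in P).\]
Thus $[c(g),c(h)]v$ is a locally constant function on $G/B\times G/B$, which vanishes if $g$ or $h$ lies in $B$. This defines a $P$-map $\pi\to i(i(\pi))$, which must be zero. In the same way, $c(g)^{|k|}-c(g)$ defines a $P$-map $\pi\to i(\pi)$, and so it vanishes. The operators $c(g)$ therefore commute and are diagonalizable over $k$.

Since $G/B$ is compact, each vector is a finite sum of joint eigenvectors. So $\pi=\bigoplus_f\pi_f$, where $f:G\to k$ runs over locally constant functions with $f(1)=0$ and $f(gb)=f(g)+\mu(b)$. The group $P$ permutes the summands by left translation of $f$. Choose $f$ with $\pi_f\neq0$, and let $H\subset P$ be its stabilizer, which is open.

Suppose that $H$ is compact. Choose a nonempty compact open subset $K\subset N$ stable under the affine action of $H$. For $b\in P$ and $v\in\pi_f$, send $bv$ to $1_{bK}\otimes bv$, and send the remaining summands to zero. This is a nonzero map $\pi\to i(\pi)$, a contradiction.

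So $H$ is not compact, and then $H\cap N$ is unbounded. It is also stable under multiplication by an open subgroup of $\cO_F^\times$, so $H\supset N$. Hence $f\left(\begin{smallmatrix}x&1\\1&0\end{smallmatrix}\right)$ is independent of $x$. But
\[\begin{pmatrix}x&1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\x^{-1}&1\end{pmatrix}\begin{pmatrix}x&1\\0&-x^{-1}\end{pmatrix},\]
so this value is $\mu(-x^{-1})$ for large $x$. It follows that $\mu=0$.
\end{proof}

\section{The cohomology of Shimura curves}

\subsection{Global data}\label{global}

Let $\mathsf L$ be a totally real field with a place $v$ such that $\mathsf L_v=F$. Let $\mathsf D$ be a quaternion division algebra over $\mathsf L$, split at $v$ and at exactly one infinite place. Let $\mathrm{Sh}=\varprojlim_U\mathrm{Sh}_U$ be its tower of Shimura curves, and put
\[\widetilde H^i=\varinjlim_UH^i_{\text{\'et}}(\mathrm{Sh}_{U,\overline{\mathsf L}},\Lambda[1/p]/\Lambda).\]
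Fix a level $U^v$ away from $v$ and a representation $\bar r$ of $G_{\mathsf L}$ with $\bar r|_{G_F}\simeq\rb$. Assume that the \emph{Hecke eigenspace} $\Hom_{G_{\mathsf L}}(\bar r,\widetilde H^1)^{U^v}$ is nonzero. We call these choices a \emph{global datum}.

We allow $\bar r$ to be defined over a finite extension $k'$ of $k$. All our constructions commute with this extension. They give the same result for an $R\otimes W(k')$-module whether we work over $k$ or over $k'$, so we suppress $k'$.

Let $\m$ be the maximal ideal attached to $\bar r$, and let $\bT$ be the completed Hecke algebra acting faithfully on $(\widetilde H^1)^{U^v}_\m$. We use the following standard facts (see \cite[\S4]{BDJ10}, \cite{Car94} and \cite[\S5]{Sch18}).
\begin{itemize}
\item The ring $\bT$ is Noetherian and carries a deformation $r$ of $\bar r$. We have $(\widetilde H^1)^{U^v}_\m=r\otimes_{\bT}\Pi$ for an admissible representation $\Pi$ of $G$, and $\Pi[\m]$ is the Hecke eigenspace. Restricting $r$ to $G_F$ makes $\bT$ an $R$-algebra.
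\item The center of $G$ acts on $\Pi$ through a character $\psi:F^\times\to R^\times$ independent of the datum. It corresponds to $\det\rho$ up to a fixed cyclotomic twist.
\item $\Pi$ is injective as a representation of $N_m$. Indeed, $N_m$ acts freely on the tower, and the cohomology localized at $\m$ lies in degree one at every level.
\end{itemize}

\begin{prop}\label{dense}
Global data exist, and the kernels of the maps $R\to\bT$ have zero intersection.
\end{prop}

\begin{proof}
By \cite[Thm.~6.1]{BIP23}, the potentially crystalline lifts of $\rb$ with Hodge--Tate weights $\{0,1\}$ are Zariski dense in the framed deformation ring, which is reduced and $p$-torsion free. These lifts are potentially diagonalizable (\cite[Lem.~4.4.1]{GK14}).

Carry out the patching construction of \cite[\S2]{CEG16} for $n=2$. Use a totally real field with at least two places above $p$. At the places above $p$ other than $v$, use weight zero and a supercuspidal type; an induced lift of $\rb$ provides such a type. Every potentially diagonalizable lift lies in the support of the patched module of its type (\cite[proof of Cor.~5.4]{CEG16}).

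These patched modules are limits of quotients of spaces of weight zero forms on a definite unitary group of rank two. The ring $R$ acts on those spaces through reduced $p$-torsion free Hecke algebras. So an element of $R$ is zero if it vanishes on the local Galois representations of all these forms.

After base change to the CM field, each such form is a finite order twist of the base change of a Hilbert eigenform of parallel weight two. Twisting the Hilbert form by a finite order character, we can arrange that the Galois representations agree at $v$. The Hilbert form is supercuspidal at another finite place. By the Jacquet--Langlands correspondence it occurs on a Shimura curve split at $v$, so it gives a point of some $\bT$.
\end{proof}

\subsection{The Igusa stack}

Let $\mathrm{Bun}$ be the stack of rank two bundles on the Fargues--Fontaine curve. Let $\bP\to Y$ be the projective line bundle that classifies subsheaves $\cE\subset\cO^2$ of colength one at $x\in Y$.

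We use \cite[Thm.~I]{DvHKZ}, together with the axioms of \cite[Def.~5.4]{Kim25} which are verified there. They give a v-stack $\mathrm{Ig}\to\mathrm{Bun}$, with an action of $\mathsf D^\times(\bA_f^v)$, and an isomorphism over $Y$
\begin{equation}\label{igusa}
\mathrm{Sh}_F^\diamond/\varphi^\Z\simeq\mathrm{Ig}\times_{\mathrm{Bun}}\bP.
\end{equation}
It is equivariant for $G\times\mathsf D^\times(\bA_f^v)$, where $\bA_f^v$ denotes the finite ad\`eles away from $v$.

To obtain this form, we trivialize the bundles at the other places above $p$, where the Hodge cocharacter is trivial. We can divide by Frobenius because it acts trivially on the Igusa stack. We identify $\mathsf D_v^\times$ with $G$, once and for all, so that the modifications are subsheaves of $\cO^2$.

Let $\cG$ be the derived direct image of $\Lambda[1/p]/\Lambda\otimes\bO$ from $\mathrm{Ig}$ to $\mathrm{Bun}$. By \eqref{igusa} and (Q3), its cohomology sheaves lie in $\cQ(\bP)$ after pullback. The primitive comparison theorem (\cite[Thm.~5.1]{Sch13b}), together with (Q2) and (Q3), gives
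\begin{equation}\label{prim}
R^i(\bP\to Y)_*\cG=\widetilde H^i\otimes\bO.
\end{equation}

The ordinary locus is controlled by the next lemma. For $x\in Y(C)$, put $\widetilde N=H^0(\cO(x))$. It contains $N=H^0(\cO)$, and $\widetilde N/N$ is an affine line.

\begin{lem}\label{ordinary}
Let $\cJ$ be firm over $C$, with an action of $\widetilde N$, and let $s\in H^0(\omega)(C)$.
\begin{enumerate}
\item If $s(x)\neq0$, then $H^j_c(N,\cJ(s))=0$ for all $j$.
\item $H^0_c(N,\cJ(s))=0$ for every $s$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $M=H^j_c(N,\cJ(s))[p]$ is nonzero. The group $\widetilde N$ acts on $M$ through $\cJ$, and $N$ acts by $\chi_s$. Enlarge $C$ to be spherically complete with value group $\mathbb R_{>0}$. Then $C/\m_C$ is an injective $\cO_C$-module. So we can choose $m\in M$ and a linear map $\lambda:M\to C/\m_C$ with $|\lambda(m)|>1$.

The function $u\mapsto\lambda(um)$ is bounded. After rescaling, it gives a section $f$ of some $\cO^\circ/\xi$ on $\widetilde N$, with $\sup|f|=1$ and $f(u+n)=\chi_s(n)f(u)$. For fixed $u'$, the product $f(u'+u)f(-u)$ descends to $\widetilde N/N$. By Lemma \ref{liou}(1), after replacing $\xi$ by $\xi^{1/p}$, we have
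\[f(u)f(u')=f(0)f(u+u').\]
Hence $f(0)$ is a unit, and $f/f(0)$ is a character. The limit of $(f(p^{-n}u)/f(0))^{p^n}$ is then a homomorphism $\widetilde N\to1+\cO^{\circ\circ}$ extending $\chi_s$.

The functor $H^0$ is fully faithful on bundles of positive slope on the curve of $\Q_p$ (\cite[Thm.~1.2]{LB18}). So this homomorphism is $e\circ s'$ for a map $s':\cO(x)\to\omega$. Then $s=s'|_{\cO}$ vanishes at $x$, a contradiction.

(2) Let $m\in\cJ(s)^{N_l}$. Choose a section $s_1$ of $\omega(-1)$ with $s_1(x)\neq0$, and consider $s+s_1t$ for $t\in\bD_C$. As $m$ is torsion, it remains $N_l$-invariant over a small disc around $t=0$.

The $t$ for which $s+s_1t$ vanishes at $x$ lie in one coset of an $F$-line. We may choose the disc so that its boundary circle avoids them. By (1) and quasi-compactness, some corestriction of $m$ vanishes on the circle. Sections of $\cJ$ on the disc embed in sections on the circle, so this corestriction also vanishes at $t=0$.
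\end{proof}

\subsection{The Fourier transform of completed cohomology}

\begin{thm}\label{lg}
There is a discrete $\bT$-module $W$ such that $\cW^0(\Pi)\simeq\cS(W)$.
\end{thm}

\begin{proof}
We verify the hypotheses of Proposition \ref{recog}.

\step{1} A sheaf in degree $d+1$.

Let $S$ be strictly totally disconnected and $E\in Y^{(d+1)}(S)$. Let $V_E$ be the v-sheaf of extensions
\[0\to\omega(-E)\to\cE\to\cO\to0.\]
It maps to $\mathrm{Bun}$. The splittings of the pushout along $\omega(-E)\subset\omega$ form an $H^0(\omega)$-torsor on $V_E$. Through $[e]$, this torsor defines an invertible $\bA$-module $\mathbb L_E$. Put
\[\cB(E)=\varinjlim_KH^1_K(V_E,\cG\otimes\mathbb L_E),\]
where $K$ runs over the closed quasi-compact subsets. This group is functorial in $S$, and it depends only on $E$.

\step{2} An exact sequence.

Suppose that $E=D+x$, and choose $s\in Z(S)$ with divisor $D$. In the fiber $\bP_x$, a point $z$ of the affine line corresponds to
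\[\cE_z=\{(f_1,f_2)\in\cO^2:f_1(x)=zf_2(x)\}.\]
This is an extension of $\cO$ by $\cO(-x)$, and $s$ identifies $\cO(-x)$ with $\omega(-E)$. The group $N$ acts by translations. The sequence $0\to\cO(-x)\to\cO\to\cO|_x\to0$ shows that $V_E$ is the quotient of the affine line by $N$. On the affine line, the standard splitting of $\cO^2$ trivializes $\mathbb L_E$. We choose the sign in the definition of $\mathbb L_E$ so that $N$ then acts by $[\chi_s]^{-1}$. The remaining point of $\bP_x$ is $\cE_\infty=\cO\oplus\cO(-x)$, on which $\widetilde N$ acts by unipotent automorphisms.

Choose $r_m$ slightly larger than $|p|^{-m}$. Let $O_m=\{|z|\geq r_m\}\subset\bP_x$, and let $K_m$ be its closed complement. Consider the triangles
\[R\Gamma_{K_m}([\bP_x/N_m],\cG(s))\to R\Gamma([\bP_x/N_m],\cG(s))\to R\Gamma([O_m/N_m],\cG(s)).\]
Pass to the colimit over $m$, by enlarging supports and taking traces.

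The translates of $\{|z|\le r_m\}$ by $N/N_m$ are disjoint. So the quotients $\{|z|\le r_m\}/N_m$ are open subspaces of $V_E$, and they exhaust it. The first colimit therefore has $H^1$ equal to $\cB(E)$.

The second is computed by the groups $H^j_c(N,\widetilde H^i\otimes\bO(s))$, by \eqref{prim}. The group $N$ acts trivially on $\widetilde H^0$, by strong approximation. So the terms with $i=0$ vanish, by Lemma \ref{ordinary}(1) applied at a point outside $D$. Its $H^1$ is thus $\cW^0(\widetilde H^1)$.

The third is computed by the groups $H^j_c(N,\cJ^i(s))$, by (Q2), where $\cJ^i$ is the $i$-th cohomology sheaf of $\cG$ at $\cE_\infty$. By Lemma \ref{ordinary}(2), its $H^0$ vanishes and its $H^1$ is $\mathcal C=H^1_c(N,\cJ^0(s))$. We obtain an exact sequence
\begin{equation}\label{hecke}
0\to\cB(D+x)\to\cW^0(\widetilde H^1)\to\mathcal C.
\end{equation}
Here the Galois module $\widetilde H^1$ is viewed as a sheaf in the variable $x$.

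Changing $s$ amounts to acting by a diagonal element of $P$. So \eqref{hecke} is a sequence in $\cQ(Y^{(d)}\times Y)$. By Step 1, its first term descends to an object $\cB\in\cQ(Y^{(d+1)})$. By Lemma \ref{ordinary}(1), $\mathcal C$ vanishes where $x\notin D$.

The sequence is equivariant for $\mathsf D^\times(\bA_f^v)$, which acts on $\cB$. Take $U^v$-invariants, then the generalized eigenspace of $\m$, and then the common kernel of finitely many Hecke operators generating $\m^n$. These operations are left exact, and they commute with $\cW^0$. With $A=\bT/\m^n$ and $\cA=\cW^0(\Pi[\m^n])$, we get an injection $a$ as in Proposition \ref{recog}. Its cokernel embeds in $\mathcal C$, so it satisfies (a).

\step{3} Condition (b).

Fix $D'$ over $C$, and let $D=D'+x$. Without choosing $s$, the bundle $\cE_\infty$ is
\[\omega(-D)\oplus\cO(-x)=(\omega(-D')\oplus\cO)\otimes\cO(-x).\]
The group $\widetilde N=H^0(\omega(-D'))$ no longer depends on $x$. The group $N$ becomes $N_x=H^0(\omega(-D'-x))$, and $\chi_s$ is the restriction of the character $e$ of $\widetilde N$.

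Over the torsor $\bD\setminus0\to Y$, the bundle $\cE_\infty$ is constant, and its descent datum is given by scalar automorphisms. These act on $\cJ^0$ through the center of $G$. Twist $\mathcal C$ by this torsor so as to cancel the central action. The result is $H^1_c(N_x,\cJ)$, where $\cJ$ is a constant sheaf with an action of $\widetilde N$, into which we have absorbed $[e]^{-1}$.

The action of $\widetilde N$ on $H^j_c(N_x,\cJ)$ factors through the affine line $\widetilde N/N_x$. It is therefore trivial, by Corollary \ref{ff}(1). Fix $x_0\in Y(C)$. The two Hochschild--Serre spectral sequences for $N_x\times N_{x_0}$ degenerate, and in degree $d+1$ they give
\[H^1_c(N_x,\cJ)\otimes\delta_{x_0}\simeq H^1_c(N_{x_0},\cJ)\otimes\delta_x.\]
Here $\delta_x$ is the rank one local system given by the orientation of $N_x$. On $\coker a$, the center acts by $\psi$. So both twists amount to tensoring with one character $G_F\to A^\times$, independent of $D'$. This is (b).

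\medskip

Proposition \ref{recog} now gives $\cW^0(\Pi[\m^n])\simeq\cS(W_n)$. By full faithfulness, the inclusions come from injections $W_n\to W_{n+1}$. We take $W=\bigcup_nW_n$.
\end{proof}

For a discrete $R$-module $M$, put
\[\Omega(M)=H^{d-1}(Z,\cS(M))\otimes\delta^{-1}.\]
We extend this representation of $P$ to $B$ by letting the center act through $\psi$.

\begin{cor}\label{omega}
The functor $\Omega$ is exact, and $\cW^0(\Omega(M))=\cS(M)$. Each $\Omega(M)$ lies in the first category of Corollary \ref{equiv}(1) and is $P$-cuspidal. For every global datum, $\Pi\simeq\Omega(W)$ as $\bT[B]$-modules.
\end{cor}

\begin{proof}
Choose a global datum. As $\Pi$ is injective over each $N_m$, both $\cW^j(\Pi)$ and $H^j_c(N,\Pi)$ vanish for $j>0$. The group $H^0_c(N,\Pi)$ is the localization of $\Pi^{N_0}$ at the Hecke operator of $\mathrm{diag}(p,1)$. Since $\Pi$ is admissible, this is $\Ord_B\Pi$ (\cite[\S3.2]{Eme10b}).

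Suppose that it is nonzero. Then $\Ord_B(\Pi[\m])$ contains a nonzero finite subrepresentation. By Emerton's adjunction (\cite[Thm.~4.4.6]{Eme10a}), a principal series maps nontrivially to $\Pi[\m]$. Restricting to the big cell, which generates it, gives a nonzero $P$-map $i(V)\to\Pi[\m]$ with $V$ finite. This contradicts Lemma \ref{abelian} and Corollary \ref{equiv}(2).

So Corollary \ref{equiv}(1) applies to $\Pi$. It gives $\Pi\simeq\Omega(W)$, and $H^i(Z,\cS(W))=0$ for $i<d-1$.

Let $i$ be minimal with $H^i(Z,\cS(k))\neq0$. By d\'evissage, $H^i(Z,\cS(-))$ is left exact on discrete modules. As $W$ contains $k$, it is nonzero on $W$, so $i=d-1$. Hence every $\cS(M)$ lies in the second category of Corollary \ref{equiv}(1). Finally, $\Omega(k)$ is $P$-cuspidal by Lemma \ref{abelian} and Corollary \ref{equiv}(2). The general case follows by d\'evissage.
\end{proof}

\section{Deformations over Artinian rings and Banach lifts}

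\subsection{The action of $G$}

\begin{prop}\label{action}
For every discrete $R$-module $M$, the action of $B$ on $\Omega(M)$ extends uniquely to a smooth action of $G$. This action is functorial in $M$.
\end{prop}

\begin{proof}
Uniqueness and functoriality follow from Lemma \ref{borel}(1). Call $M$ good if an extension exists. Direct sums of good modules are good. By Lemma \ref{borel}(2) and the exactness of $\Omega$, so are submodules and quotients of good modules.

The module $W$ of any global datum is good. It is faithful over $\bT$, because $\Pi=\Omega(W)$ is. If $M\subset W$ is finite, then $R/\mathrm{Ann}(M)$ embeds in a power of $M$, so it is good. By Proposition \ref{dense}, these annihilators have zero intersection. By compactness, each open ideal $I\subset R$ contains a finite intersection of them. Hence $R/I$ is good. Every discrete module is a quotient of a direct sum of such modules.
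\end{proof}

We define $\pi(\rb)=\Omega(k)$. A deformation $\rho_A$ over $A\in\Art(\Lambda)$ makes $A$ an $R$-algebra, and we put $\pi(\rho_A)=\Omega(A)$. The functor $\Omega$ is exact and commutes with direct sums. So $\Omega(M)=\pi(\rho_A)\otimes_AM$ for every $A$-module $M$, and $\pi(\rho_A)$ is flat over $A$, hence free. We have thus constructed a morphism
\begin{equation}\label{morphism}
\Def_{\rb}\longrightarrow\Def_{\pi(\rb)}.
\end{equation}
By Lemma \ref{borel}(1), the isomorphism $\Pi\simeq\Omega(W)$ is $G$-linear.

\subsection{Proof of the main results}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\pb=\pi(\rb)$. For any global datum,
\[\Pi[\m]=\Omega(W[\m])=\pb\otimes_kW[\m].\]
So $\pb$ is admissible, and every Hecke eigenspace is a finite direct sum of copies of it. By Corollary \ref{omega}, $\End_P(\pb)=\End(\cS(k))=k$. Hence $\Def_{\pb}$ is pro-represented by a ring $R_{\pb}$, with tangent space $\Ext^1_{k[G]}(\pb,\pb)$ (\cite[Prop.~3.7, Thm.~3.8]{Sch13a}; see also \cite[\S4]{HSS}).

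Consider the maps
\[H^1(G_F,\ad\rb)\to\Ext^1_{k[G]}(\pb,\pb)\to\Ext^1_{k[P]}(\pb,\pb)\xrightarrow{\cW^0}\Ext^1_{\cQ_k(Y^{(d)})}(\cS(k),\cS(k)).\]
The first is the tangent map of \eqref{morphism}. The second is injective by Proposition \ref{centre}. The third is bijective by Corollary \ref{equiv}. The composite is the bijection of Proposition \ref{ext}. So the tangent map is bijective.

Condition \eqref{gen} excludes $\rb\simeq\rb\otimes\bar\varepsilon$, so $H^2(G_F,\ad\rb)=0$ by local duality. By the Euler characteristic formula, $R$ is a power series ring over $\Lambda$ in $4d+1$ variables. The homomorphism $R_{\pb}\to R$ is bijective on tangent spaces. Hence it is surjective and $R_{\pb}$ is Noetherian. As $R$ is formally smooth, it has a section. That section is also bijective on tangent spaces, hence surjective. So $R_{\pb}\simeq R$, which proves (1) and (2).

Let $\cO_E$ be the ring of integers of a finite extension of $\Lambda[1/p]$ with residue field $k$. By \cite[\S\S3.5, 4.3]{HSS}, the Banach lifts of $\pb$ over $E$ are its deformations over $\cO_E$, and these are classified by the maps $R_{\pb}\to\cO_E$. This proves (3).
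\end{proof}

\begin{proof}[Proof of Corollary \ref{ind}]
Since $\End_{k[G]}(\pb)=k$, every deformation of $\pb$ over $A\in\Art(\Lambda)$ has endomorphism ring $A$. So in a deformation of $\pb\boxtimes\bar\chi$, the torus acts by a character. The universal deformation ring of $\pb\boxtimes\bar\chi$ is therefore $R_{\pb}\widehat\otimes_\Lambda R_{\bar\chi}$. Now apply Theorem \ref{main} and \cite[Thm.~1.1]{HSS}, which requires no genericity when $F\neq\Q_p$.
\end{proof}

\begin{thebibliography}{DvHKZ}
\bibitem[ALBM]{ALBM} J.~Ansch\"utz, A.-C.~Le Bras, L.~Mann, \emph{A 6-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve}, arXiv:2412.20968.
\bibitem[BDJ10]{BDJ10} K.~Buzzard, F.~Diamond, F.~Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).
\bibitem[BHH21]{BHH21} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, arXiv:2102.06188.
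\bibitem[BHH22]{BHH22} \bysame, \emph{Multivariable $(\varphi,\cO_K^\times)$-modules and local-global compatibility}, arXiv:2211.00438.
\bibitem[BHH23]{BHH23} \bysame, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234 (2023).
\bibitem[BHH26]{BHH26} C.~Breuil, F.~Herzig, Y.~Hu, K.~Kozio\l, S.~Morra, B.~Schraen, S.~W.~Shin, \emph{To be or not to be local}, arXiv:2606.28818.
\bibitem[BIP23]{BIP23} G.~B\"ockle, A.~Iyengar, V.~Pa\v{s}k\={u}nas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023).
\bibitem[BP12]{BP12} C.~Breuil, V.~Pa\v{s}k\={u}nas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).
\bibitem[BS17]{BS17} B.~Bhatt, P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[Car94]{Car94} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
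\bibitem[CEG16]{CEG16} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\={u}nas, S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
\bibitem[Col10]{Col10} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem[CW21]{CW21} P.~Colmez, S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, preprint (2021).
\bibitem[Dri83]{Dri83} V.~Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}, Amer. J. Math. 105 (1983).
\bibitem[DvHKZ]{DvHKZ} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[Eme10a]{Eme10a} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).
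\bibitem[Eme10b]{Eme10b} \bysame, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups II}, Ast\'erisque 331 (2010).
\bibitem[FS21]{FS21} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GK14]{GK14} T.~Gee, M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).
\bibitem[HSS]{HSS} J.~Hauseux, T.~Schmidt, C.~Sorensen, \emph{Deformation rings and parabolic induction}, J. Th\'eor. Nombres Bordeaux 30 (2018).
\bibitem[Kim25]{Kim25} D.~Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.
\bibitem[Kis10]{Kis10} M.~Kisin, \emph{Deformations of $G_{\Q_p}$ and $\GL_2(\Q_p)$ representations}, Ast\'erisque 330 (2010).
\bibitem[Lau87]{Lau87} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).
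\bibitem[LB18]{LB18} A.-C.~Le Bras, \emph{Espaces de Banach--Colmez et faisceaux coh\'erents sur la courbe de Fargues--Fontaine}, Duke Math. J. 167 (2018).
\bibitem[L\"ut93]{Lut93} W.~L\"utkebohmert, \emph{Riemann's existence problem for a $p$-adic field}, Invent. Math. 111 (1993).
\bibitem[Man22]{Man22} L.~Mann, \emph{A $p$-adic 6-functor formalism in rigid-analytic geometry}, arXiv:2206.02022.
\bibitem[Pa\v{s}07]{Pas07} V.~Pa\v{s}k\={u}nas, \emph{On the restriction of representations of $\GL_2(F)$ to a Borel subgroup}, Compos. Math. 143 (2007).
\bibitem[Pa\v{s}10]{Pas10} \bysame, \emph{Extensions for supersingular representations of $\GL_2(\Q_p)$}, Ast\'erisque 331 (2010).
\bibitem[Sch13a]{Sch13a} T.~Schmidt, \emph{On unitary deformations of smooth modular representations}, Israel J. Math. 193 (2013).
\bibitem[Sch13b]{Sch13b} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
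\bibitem[Sch17]{Sch17} \bysame, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Sch18]{Sch18} \bysame, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[Schr15]{Schr15} B.~Schraen, \emph{Sur la pr\'esentation des repr\'esentations supersinguli\`eres de $\GL_2(F)$}, J. Reine Angew. Math. 704 (2015).
\bibitem[Stacks]{Stacks} \emph{The Stacks project}.
\bibitem[SW20]{SW20} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207 (2020).
\bibitem[Wu21]{Wu21} Z.~Wu, \emph{A note on presentations of supersingular representations of $\GL_2(F)$}, Manuscripta Math. 165 (2021).
\end{thebibliography}

\end{document}
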